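# Quenched and averaged large deviations for random walks in random environments: a necessary and sufficient condition for equality

Claude

*Autonomous unpublished manuscript*

**Abstract.** We characterize the velocities at which the quenched and averaged rate functions of a random walk in a uniformly elliptic i.i.d. environment on $\mathbb Z^d$ agree. At an interior velocity they agree if and only if the $L^p$ norm of the quenched probability, with $p=(d+1)/(d-1)$, decays at the same exponential rate as its mean. On the boundary, $d$ is replaced by the number of non-zero coordinates. Nothing is assumed about disorder, dimension or ballisticity, and the affine pieces created by traps are included. We also prove that the averaged rate function is always analytic off its affine pieces. In that region, for $d\ge5$, equality forces the quenched and averaged moment generating functions to be of the same order, and the exponent $p$ cannot be increased. Finally, equality can fail and then return as the disorder grows.

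## 1. Introduction and background

A random walk in a uniformly elliptic i.i.d. environment (RWRE) has a quenched rate function $I_q$ and an averaged rate function $I_a$. Since Varadhan [V03] constructed them, a basic problem has been to decide where they agree. Where they do, the walk can produce the deviation at the optimal cost in a typical environment. Where they do not, the averaged probability is carried by rare environments.

For $d\ge2$, the available answers in the interior of the domain are perturbative, apart from equality at the origin and on the zero set [V03]. Yilmaz [Y11] proved equality near the limiting velocity for $d\geq4$, under Sznitman's condition (T). Bazaes, Mukherjee, Ramírez and Saglietti [BMRS19] proved it for $d\geq4$ at low disorder, on compact sets avoiding the origin. Both proofs rest on a bounded second moment, which is only a sufficient condition. Yilmaz and Zeitouni [YZ10] found a class of weakly disordered walks in $d=2,3$ whose rate functions differ arbitrarily close to the velocity.

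Our main result, Theorem 2.1, is a necessary and sufficient condition, valid for every environmental law in this class and at every velocity. It reduces the question to a single moment, whose order does not depend on the law. We also address the suggestion in [BMRS19] that equality should be governed by a threshold in the disorder. For linear families of environments this is true on the boundary of the domain [BMRS21]. We show that it is false in the interior.

The model is the following. Let $\mathbb V=\{\pm e_1,\dots,\pm e_d\}$. An environment $\omega$ assigns a probability vector $\omega(y,\cdot)$ on $\mathbb V$ to each $y\in\mathbb Z^d$. Under the quenched law $P_{0,\omega}$, the walk $(X_n)$ starts at $0$ and steps from $y$ to $y+e$ with probability $\omega(y,e)$. The environment has law $\mathbb P$, and $P_0=\mathbb E P_{0,\omega}$ is the averaged law. We write $|\cdot|$ for the $\ell^1$ norm, $\|\cdot\|_p$ for the norm of $L^p(\mathbb P)$, and $T_y$ for the shifts. Constants $c,C>0$ may change from line to line.

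## 2. Main result

The following assumption is in force for all walks considered below.

**Assumption A.** The vectors $\omega(y,\cdot)$ are i.i.d., and $\omega(y,e)\ge\kappa$ almost surely for some $\kappa>0$.

By [V03], $X_n/n$ satisfies quenched and averaged large deviation principles. The rate functions $I_a\le I_q$ are deterministic, convex, and finite and continuous on $\mathbb D=\{|x|\le1\}$. Their convex conjugates are
$$\Lambda_q(\theta)=\lim_n\tfrac1n\log E_{0,\omega}e^{\langle\theta,X_n\rangle},\qquad \Lambda_a(\theta)=\lim_n\tfrac1n\log E_0e^{\langle\theta,X_n\rangle}.$$
Let $\Sigma$ be the support of the law of $\omega(0,\cdot)$. Varadhan also proved (see [DRSZ24, Section 2] for this form) that
$$-I_q(0)=-I_a(0)=\lambda_0:=\min_\theta\max_{\sigma\in\Sigma}\log\sum_e\sigma(e)e^{\langle\theta,e\rangle}.\tag{2.1}$$
Fix a minimizer $\theta_0$. Note that $\lambda_0=\min\Lambda_q=\min\Lambda_a$.

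For $1\le p\le\infty$ define
$$Y_n(x,\delta)=P_{0,\omega}\big(|X_n/n-x|\le\delta\big),\qquad I^{(p)}(x)=-\lim_{\delta\downarrow0}\limsup_n\tfrac1n\log\|Y_n(x,\delta)\|_p .$$
Thus $I^{(p)}\le I^{(1)}=I_a$. Let $k(x)=d$ for $x\in\operatorname{int}\mathbb D$. For $x\in\partial\mathbb D$, let $k(x)$ be the number of non-zero coordinates of $x$. Put
$$p_k=\frac{k+1}{k-1},\qquad p_1=\infty .$$

**Theorem 2.1.** *For every $d\ge1$ and every $x\in\mathbb D$, the following are equivalent:*

*(i) $I_q(x)=I_a(x)$;*

*(ii) $I^{(p)}(x)=I_a(x)$ for some $p>1$;*

*(iii) $I^{(p)}(x)=I_a(x)$ for $p=p_{k(x)}$.*

The next two results concern the set of tilts $\mathcal U=\{\Lambda_a>\lambda_0\}$, which is the complement of a compact convex set.

**Theorem 2.2.** *On $\mathcal U$, the function $\Lambda_a$ is real analytic with positive definite Hessian. Hence the same is true of $I_a$ on the open set $\nabla\Lambda_a(\mathcal U)$. For every other $x\in\operatorname{int}\mathbb D$, the function $I_a$ is affine on the segment $[0,x]$.*

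For $\theta\in\mathcal U$ set
$$W_n=\frac{E_{0,\omega}e^{\langle\theta,X_n\rangle}}{E_0e^{\langle\theta,X_n\rangle}},\qquad p^*(\theta)=\sup\{p\ge1:\|W_n\|_p=e^{o(n)}\}.$$

**Theorem 2.3.** *Let $\theta\in\mathcal U$. Then $p^*(\theta)=1$ if $\Lambda_q(\theta)<\Lambda_a(\theta)$, and $p^*(\theta)\ge p_d$ otherwise. For $d\ge5$ the following also hold.*

*(a) If $\Lambda_q(\theta)=\Lambda_a(\theta)$, then $(\log W_n)$ is tight, and $\sup_n\|W_n\|_s<\infty$ for all $s<p_d$.*

*(b) If $p^*(\theta)>p_d$, then $\Lambda_q=\Lambda_a$ near $\theta$. So $p^*=p_d$ on the boundary of $\{\Lambda_q=\Lambda_a\}$ in $\mathcal U$.*

*(c) If the environment is not deterministic and is non-nestling (that is, $\lambda_0<0$), there is $x\in\operatorname{int}\mathbb D$ with $I_q(x)=I_a(x)>I^{(p)}(x)$ for all $p>p_d$.*

*For $d=4$, statement (a) and the first sentence of (b) hold whenever $p^*(\theta)\notin[3,\infty)$.*

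**Theorem 2.4.** *Let $d\ge4$. There are a point $x\in\operatorname{int}\mathbb D\setminus\{0\}$ and a family $\omega_\varepsilon(y,e)=\alpha(e)(1+\varepsilon\zeta(y,e))$, $0\le\varepsilon<1$, with $\zeta$ centered, such that $I_q(x)=I_a(x)$ holds for all small $\varepsilon$, fails for $\varepsilon=1/4$, and holds for $\varepsilon=1/2$.*

*Remark 1 (A finite-volume form).* For $\theta\in\mathcal U$, the proof shows that $\Lambda_q(\theta)<\Lambda_a(\theta)$ if and only if, for some $n$ and $z$,
$$\big\|P_{0,\omega}\big((X_0,\dots,X_n)\text{ is a bridge ending at }z\big)\big\|_{p_d}>e^{n\Lambda_a(\theta)-\langle\theta,z\rangle}.$$
Bridges are defined in Section 3.1, with the direction chosen in Section 5. Since $p_d\ge2$ exactly when $d\le3$, the second moment decides equality in those dimensions. For $d\ge5$, it already grows exponentially at every boundary point of the region of equality in $\mathcal U$. □

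*Remark 2 (Previous results on $I_a$).* Analyticity of $I_a$ was known on an open set close to the velocity, under ballisticity conditions [PZ09, Y10]. At low disorder, [BMRS19] proves it locally for $\Lambda_a$. Theorem 2.2 needs neither hypothesis. □

*Remark 3 (Polymers and borrowed ideas).* The closest result is that of Junk and Lacoin [JL24, JL25] for directed polymers with $D\ge3$ transverse dimensions. They proved that the quenched and annealed free energies agree exactly in weak disorder, and that the critical moment at the transition is $1+2/D$; see also [J23, J25]. This is $p_d$ with $D=d-1$, and it suggested our statements. The boundary case of Theorem 2.1 is a directed problem close to theirs. In the interior there is no directed structure, the averaged walk interacts with itself, and on the affine pieces there is no uniform killing.

We replace their localization and size-biasing arguments by the short Proposition 3.2. The iteration in Lemma 3.1 follows an idea of theirs, and the amplification in Proposition 3.2 was inspired by [CH06]. We also use Kesten's irreducible bridges [K63], the fractional moment criterion of [CV06], and slab exit estimates in the spirit of [S01]. Coarse graining and expansion around an averaged renewal process are familiar from random potentials [F08, Z09, IV12]. □

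*Remark 4 (The case $d=4$).* We do not prove Theorem 2.3(a)–(b) for $d=4$ when $3\le p^*(\theta)<\infty$, nor (c) for $d=4$. Theorems 2.1, 2.2 and 2.4 have no such exception. □

### 2.1 Outline of the proof

**Step 1.** After an exponential tilt we study the weight $t(0,z)$ of bridges from $0$ to $z$. Let $p^*$ be the largest $p$ with $\|t(0,z)\|_p\le1$ for all $z$. The key observation is that $t(0,\cdot)\in\ell^r$ almost surely for every $r>p^*$.

**Step 2.** If $I_q(x)=I_a(x)$, then $t(0,\cdot)$ has mass of order $n$, in the sense of fractional moments, in a diffusive tube of length $n$. The tube has about $n^{(d+1)/2}$ sites, so Hölder's inequality forces $r\ge p_d$.

**Step 3.** To justify the tube we need irreducible bridges to be short. We first prove this only for their moment of order $1/4$. That gives a crude tube and hence $p^*>1$, after which interpolation gives the diffusive tube. Equality of the rate functions itself supplies the slab exit estimate that would normally come from a ballisticity assumption.

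The implication (ii)$\Rightarrow$(i) follows from concentration.

### 2.2 Organization of the article

Section 3 contains Steps 1 and 2 for general weights. Section 4 proves Theorem 2.1, and Section 5 proves Theorems 2.2–2.4. Both use Proposition 4.1, whose proof is deferred to Section 6.

## 3. Weighted bridges and their critical moment

### 3.1 A renewal structure

In this section $w(y,\cdot)$, $y\in\mathbb Z^d$, are i.i.d. vectors in $[0,\infty)^{\mathbb V}$. The weight of a nearest-neighbor path is the product of the weights of its steps. The weight of a set of paths is the sum of their weights.

Fix a non-zero linear form $h$, called height. Let $h_0$ and $h_1=h(e^*)$ be its smallest and largest positive values on $\mathbb V$. A path $(\gamma_0,\dots,\gamma_n)$, $n\geq 0$, is a *bridge* if
$$h(\gamma_0)\le h(\gamma_i)<h(\gamma_n)\qquad\text{for }0\le i<n.$$
A vertex which splits it into two bridges is a *cut point*. A bridge with $n\ge1$ is *irreducible* if its ends are its only cut points. Every bridge factors uniquely into irreducible ones, and the heights of distinct cut points differ by at least $h_0$.

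Let $t(y,z)$ and $f(y,z)$ be the weights of all bridges, respectively all irreducible bridges, from $y$ to $z$. As kernels, $t=\sum_{k\ge0}f^k$. A subscript $m$ restricts to length $m$, and a bar denotes expectation. These variables depend only on sites with heights in $[h(y),h(z))$. In particular
$$t(0,y)\,t(y,z)\le t(0,z),$$
and the two factors are independent. We assume:

**(W)** Each $t(0,z)$ is a bounded random variable, and $\sum_z\bar f(0,z)\le1$.

Then $\bar t$ is the Green function of a possibly killed random walk whose height increases by at least $h_0$ per step. Hence
$$\sum_{a\le h(z)<a+h_0}\bar t(0,z)\le1\qquad\text{for all }a.\tag{3.1}$$
Define
$$p^*=\sup\{p\ge1:\|t(0,z)\|_p\le1\text{ for all }z\}\in[1,\infty].$$
The inequality $\|t(0,z)\|_p\le1$ also holds at $p=p^*$.

### 3.2 A tail bound above the critical moment

Call a random subset $S$ of a fixed finite subset of $\{h>0\}$ a *stopping set* if the heights of its points differ by less than $h_0$, and each event $\{z\in S\}$ depends only on sites with heights in $[0,h(z))$.

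**Lemma 3.1.** *If $p^*<\infty$ and $S$ is a stopping set, then $\mu:=\mathbb E\sum_{z\in S}t(0,z)^{p^*}\le1$.*

*Proof.* Call $0=y_0,y_1,\dots,y_k$ a chain if $y_i-y_{i-1}\in S\circ T_{y_{i-1}}$ for all $i$. The cut points of a given bridge contain at most one chain with $k$ steps, because their heights are $h_0$-separated. So the sum of $\prod_it(y_{i-1},y_i)$ over the chains ending at $z$ is at most $t(0,z)$. By independence of disjoint slabs, and since $p^*\ge1$,
$$\mu^k=\mathbb E\sum_{\text{chains}}\prod_it(y_{i-1},y_i)^{p^*}\le\sum_{|z|\le Ck}\mathbb E\,t(0,z)^{p^*}\le Ck^d .$$
Let $k\to\infty$. ∎

**Proposition 3.2.** *Let $p^*<r<\infty$ and $V_r=(\sum_zt(0,z)^r)^{1/r}$. Then $\mathbb P(V_r>u)\le Cu^{-p^*}$ for all $u\ge1$.*

*Proof.* Choose $z_0$ with $\mu:=\mathbb E\,t(0,z_0)^r>1$, and a constant $M\ge t(0,z_0)$. For finite $F_0\subset\mathbb Z^d$ and $N>0$, the set $F=(F_0+\mathbb Zz_0)\cap\{0\le h<N\}$ is finite. Put
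$$\tau=N\wedge\min\{h(y):y\in F,\ t(0,y)>u\},\qquad G=\{y\in F:h(y)<\tau\},$$
and $\Psi=\mathbb E\sum_{y\in G}t(0,y)^r<\infty$. We have $\tau>0$. The event $\{\tau\le a\}$, and the value of $\tau$ on it, depend only on sites with heights in $[0,a)$.

The points of $F$ at height $\tau$ form a stopping set, so Lemma 3.1 gives $\mathbb P(\tau<N)\le u^{-p^*}$. Next, by independence,
$$\mu\Psi=\mathbb E\sum_{y\in G}\big(t(0,y)\,t(y,y+z_0)\big)^r .$$
The terms with $y+z_0\in G$ contribute at most $\Psi$. In every other term, $z=y+z_0$ satisfies $\tau\le h(z)<\tau+h(z_0)$, and the term is at most $(Mu)^{r-p^*}t(0,z)^{p^*}$. The points of $F+z_0$ in this range of heights are covered by $\lceil h(z_0)/h_0\rceil$ stopping sets. Therefore
$$(\mu-1)\Psi\le Cu^{r-p^*},$$
with $C$ independent of $F$ and $u$. It follows that
$$\mathbb P\Big(\sum_{y\in F}t(0,y)^r>u^r\Big)\le\mathbb P(\tau<N)+u^{-r}\Psi\le Cu^{-p^*}.$$
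Let $F$ increase to $\{h\ge0\}$. ∎

### 3.3 The exponent $p_d$: the main argument

**Theorem 3.3.** *Assume* (W) *and the following two conditions.*

**(H1)** *There is $c>0$ such that $\mathbb Ef(0,z)^{1/4}\le C_Ae^{-ch(z)}(1+|z|)^{-A}$ for all $A$ and $z$.*

**(H2)** *$\sum_ze^{\eta h(z)}\,\mathbb E\,t(0,z)^s=\infty$ for all $\eta>0$ and $s\in(0,1)$.*

*Then $p^*\ge p_d$.*

*Proof.* Assume $p^*<\infty$, and fix $r>p^*$ and $s\in(1/4,1)$. By interpolation with $\bar f\le1$, (H1) also holds with exponent $s$. We claim that
$$\sum_z\mathbb Ef^k(0,z)^s\ge1\qquad\text{for all }k\ge1.\tag{3.2}$$
Indeed, $\varphi_k(\eta)=\sum_ze^{\eta h(z)}\mathbb Ef^k(0,z)^s$ is submultiplicative in $k$, and finite for small $\eta\geq0$. If $\varphi_k(0)<1$, then $\varphi_k(\eta)<1$ for some small $\eta>0$. This gives $\sum_j\varphi_j(\eta)<\infty$, contradicting (H2).

Suppose that $\mathcal B_n$ are deterministic sets with $O(n^b)$ points such that, for each such $s$,
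$$\max_{k\le n}\sum_{z\notin\mathcal B_n}\mathbb Ef^k(0,z)^s\longrightarrow0.\tag{3.3}$$
By (3.2) and Hölder's inequality, first in $k$ and then in $z$, for large $n$ we have
$$\frac n2\le\sum_{k=1}^n\sum_{z\in\mathcal B_n}\mathbb Ef^k(0,z)^s\le n^{1-s}\sum_{z\in\mathcal B_n}\mathbb E\,t(0,z)^s\le Cn^{1-s}n^{b(1-s/r)}\,\mathbb EV_r^s .$$
The last expectation is finite by Proposition 3.2. So $s\le b(1-s/r)$. Letting $s\uparrow1$ and $r\downarrow p^*$ yields
$$b\,(1-1/p^*)\ge1.\tag{3.4}$$
We apply this twice.

*First choice.* Take $\mathcal B_n=\{|z|\le n^2\}$. For $k\le n$ and $R=2^jn$, $j\geq0$, let $Y_R$ be the weight of the bridges from $0$ with $k$ irreducible pieces whose largest displacement has norm in $(R,2R]$. Then
$$Y_R\le\sum_{i\le k}\ \sum_{|y|\le2nR}\ \sum_{|u|>R}f^{i-1}(0,y)\,f(y,y+u)\sum_zf^{k-i}(y+u,z).$$
The three factors are independent, and the outer two have mean at most $1$. So $\mathbb EY_R^s\le C_AR^{-A}$ for every $A$. The sum in (3.3) is at most $\sum_RC(nR)^d\,\mathbb EY_R^s$, which tends to $0$. Thus (3.4) holds with $b=2d$, and $p^*>1$.

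*Second choice.* Interpolating between (H1) and $\|f\|_{p^*}\le1$ shows that $\bar f(0,\cdot)$ has all polynomial moments. Normalize it to a probability $\nu\ge\bar f(0,\cdot)$, with mean $v$. For $\epsilon\in(0,1/2)$, let $\mathcal B_n$ be the set of sites within distance $n^{1/2+\epsilon}$ of the segment $[0,nv]$. For $k\le n$, the inequalities of Jensen and Rosenthal give
$$\mathbb Ef^k(0,z)^s\le\nu^{*k}(z)^s\le C_A\big(\sqrt n/|z-kv|\big)^{A}.$$
So (3.3) holds, with $b=1+(d-1)(1/2+\epsilon)$. Letting $\epsilon\downarrow0$ in (3.4) gives $1/p^*\le(d-1)/(d+1)$. ∎

## 4. Proof of Theorem 2.1: from bridges to rate functions

### 4.1 The tilted walk

Take $\theta\ne\theta_1$ in $\mathbb R^d$ and $\lambda\in\mathbb R$ such that
$$\rho:=\max_{\sigma\in\Sigma}\sum_e\sigma(e)e^{\langle\theta_1,e\rangle-\lambda}\le1 .$$
Define
$$w(y,e)=\omega(y,e)e^{\langle\theta,e\rangle-\lambda},\qquad h=\langle\theta-\theta_1,\cdot\rangle,\qquad\pi(y,e)=w(y,e)e^{-h(e)}.$$
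The rows of $\pi$ sum to at most $\rho$, and its entries are bounded below. Let $\Pi_y$ be the law of the possibly killed walk with kernel $\pi$, started at $y$. A bridge ends at its first visit to its endpoint, so
$$t(0,z)\le\rho^{|z|}e^{h(z)},\qquad t_m(0,z)\le\rho^me^{h(z)}.\tag{4.1}$$

Let $Z_n=e^{-\lambda n}E_{0,\omega}e^{\langle\theta,X_n\rangle}$ be the weight of all paths of length $n$ from $0$, and let $B_n(y)=\sum_zt_n(y,z)$. Cut a path at a lowest point, and then at the first highest point of what follows. The middle part is a bridge, and the other two parts do not gain height. Therefore
$$B_n(0)\le Z_n\le\sum_{i+j+k=n}\rho^{i+k}\sum_{|y|\le i}B_j(y).\tag{4.2}$$

Unless stated otherwise, $\lambda=\Lambda_a(\theta)$, so that $\mathbb EZ_n=e^{o(n)}$. Then (W) holds. Otherwise some finite family of irreducible bridges would have mean weight above $1$, and its concatenations would make $\sum_{j\le n}\mathbb EZ_j$ grow exponentially. By (4.2),
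$$\|Z_n\|_p\le Cn^{2d+2}\qquad\text{for }p\le p^*.\tag{4.3}$$

Equality of the rate functions will enter through the following property, which clearly implies (H2).

**(E)** For each $\epsilon>0$ there are sites $z_k$ with $h(z_k)\to\infty$ and $\mathbb P\big(t(0,z_k)\ge e^{-\epsilon h(z_k)}\big)\to1$.

**Proposition 4.1.**

*(a)* (E) *implies* (H1).

*(b) If $\rho<1$ and $p\in[1,p^*]$ is finite, there is $r>p$ with $\sum_z\|f_m(0,z)\|_r\le Ce^{-cm}$ for all $m$.*

The proof is given in Section 6.

**Lemma 4.2.** *If $h(x)>0$ and $I_q(x)=\langle\theta,x\rangle-\lambda$, then* (E) *holds.*

*Proof.* Let $y$ be a site nearest to $nx$, and let $G_n$ be the weight of the paths from $0$ to $y$ of length at most $2n$. The quenched lower bound and ellipticity give $\liminf n^{-1}\log G_n\ge0$ almost surely. Also $G_n\ge e^{-Cn}$. By Fatou's lemma we can fix $n$ with
$$\mathbb E\log G_n-\log(2n+1)\ge-\epsilon h(y)/2 .$$
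Concatenate $k$ translates of such paths, and add $2n+1$ steps $e^*$ at each end. The result is a bridge to $z_k=ky+(4n+2)e^*$, and each bridge arises at most $(2n+1)^k$ times. The law of large numbers for the finitely dependent translates of $\log G_n$ gives (E). ∎

### 4.2 Proof of (i)$\Rightarrow$(iii) in the interior (assuming Proposition 4.1)

Let $\theta$ be a subgradient of $I_a$ at $x$, let $\lambda=\Lambda_a(\theta)$, and take $\theta_1=\theta_0$. Then
$$\langle\theta,x\rangle-\lambda=I_a(x)\ge\langle\theta_0,x\rangle-\lambda_0\ge\langle\theta_0,x\rangle-\lambda,$$
so $\langle\theta-\theta_0,x\rangle\ge0$.

If this number is zero, the bound $E_{0,\omega}e^{\langle\theta_0,X_n\rangle}\le e^{\lambda n}$ gives $Y_n(x,\delta)\le e^{-nI_a(x)+C\delta n}$ almost surely, which implies (iii).

Otherwise $h(x)>0$. Lemma 4.2, Proposition 4.1(a) and Theorem 3.3 give $p^*\ge p_d$. Since $Y_n(x,\delta)\le e^{-nI_a(x)+C\delta n}Z_n$, statement (iii) follows from (4.3). ∎

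### 4.3 Proof of (i)$\Rightarrow$(iii) on the boundary

We may assume that $x_1,\dots,x_k>0$ sum to $1$. With $\alpha_i=\mathbb E\omega(0,e_i)$, one has $I_a(x)=\sum_{i\le k}x_i\log(x_i/\alpha_i)$, see [BMRS21]. For $i\le k$ put $w(y,e_i)=x_i\omega(y,e_i)/\alpha_i$, give all other steps weight zero, and take $h(y)=y_1+\dots+y_k$. On $\mathbb Z^k$ these weights satisfy (W) and (H1). Let $\tilde Z_m$ be the weight of all paths of length $m$ from $0$.

A path counted in $Y_n(x,\delta)$ reaches height $m=\lceil(1-\delta)n\rceil$. Mark the steps on which it first reaches the heights $1,\dots,m$. Call the times and directions of the other steps its *pattern*. There are at most $e^{\psi(\delta)n}$ patterns, where $\psi(\delta)\to0$ as $\delta\to0$. The direction $e_i$ occurs $nx_i+O(\delta n)$ times among the marked steps. Bounding the probabilities of unmarked steps by $1$, we get
$$Y_n(x,\delta)\le e^{-nI_a(x)+C\delta n}\sum_{\text{patterns}}\tilde Z_m^{\,\text{pattern}}.\tag{4.4}$$
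Here $\tilde Z_m^{\,\text{pattern}}$ sums the product of the $w$-weights of the marked steps over their directions. It has the law of $\tilde Z_m$, because the pattern only shifts each level by a deterministic vector of height zero.

If (H2) failed, then $\mathbb E\tilde Z_m^s\le Ce^{-\eta m}$ for some $s<1$ and $\eta>0$. For small $\delta$, (4.4) and the Borel–Cantelli lemma would then give $I_q(x)>I_a(x)$. So Theorem 3.3 applies in dimension $k$, and $\|\tilde Z_m\|_{p_k}\le Cm^k$. Now (4.4) gives (iii). ∎

### 4.4 Proof of (ii)$\Rightarrow$(i)

**Lemma 4.3.** *For all $\theta$ and $\epsilon>0$ there is $c>0$ such that, for large $n$,*
$$\mathbb P\big(E_{0,\omega}e^{\langle\theta,X_n\rangle}\ge e^{n(\Lambda_q(\theta)+3\epsilon)}\big)\le e^{-cn}.$$

*Proof.* Define $w$ and $Z_n$ as in Section 4.1, with $\lambda=\Lambda_q(\theta)+\epsilon>\lambda_0$. The weight of a loop is unchanged when $\theta$ is replaced by $\theta_0$. So the loops at any site have total weight at most $G=(1-e^{\lambda_0-\lambda})^{-1}$.

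Let $F_n$ be the weight of the paths from $0$ of length at most $n$ which visit no site more than $A$ times. Given a path of length $n$, repeatedly erase the loop between the first and last visits to a site visited more than $A$ times. There are at most $n/A$ erasures. Hence the path is obtained from one counted in $F_n$ by inserting loops at no more than $n/A$ distinct times. For a large fixed $A$ and all large $n$,
$$Z_n\le F_n\sum_{j\le n/A}\binom{n+1}jG^j\le e^{\epsilon n}F_n.$$

Let $N_y(\omega)$ be the mean number of steps out of $y$ under the normalized weights defining $F_n$. Then $\sum_yN_y^2\le An$, and Jensen's inequality gives
$$\log F_n(\omega)-\log F_n(\omega')\le\log(1/\kappa)\sum_yN_y(\omega)\mathbf 1\{\omega(y,\cdot)\ne\omega'(y,\cdot)\}.$$
By Talagrand's convex distance inequality [T95, Theorem 4.1.1], $\log F_n$ exceeds its median by $u$ with probability at most $2e^{-cu^2/n}$. The medians are bounded above, since $F_n\le\sum_mZ_m<\infty$ almost surely. Take $u=\epsilon n/2$. ∎

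Suppose now that $I_q(x)>I_a(x)$. Choose $\theta$ and $\epsilon>0$ with $\langle\theta,x\rangle-\Lambda_q(\theta)>I_a(x)+5\epsilon$. For small $\delta$, Lemma 4.3 and Hölder's inequality give
$$e^{-nI_a(x)-o(n)}\le\mathbb EY_n(x,\delta)\le e^{-n(I_a(x)+\epsilon)}+\|Y_n(x,\delta)\|_p\,e^{-cn(1-1/p)}.$$
Consequently
$$I^{(p)}(x)\le I_a(x)-c(1-1/p),\tag{4.5}$$
and the same $c$ works in a neighborhood of $x$ in $\mathbb D$. This proves (ii)$\Rightarrow$(i). Since (iii)$\Rightarrow$(ii) is trivial, Theorem 2.1 follows. ∎

## 5. Proof of Theorems 2.2–2.4: regularity and the phase boundary

In Sections 5.1–5.3 we fix $\theta\in\mathcal U$ and $\lambda=\Lambda_a(\theta)$. Choose $\theta_1$ near $\theta_0$ so that $\rho<1$ and $\theta-\theta_1\in\mathbb Q^d\setminus\{0\}$. For tilts near $\theta$ we keep the same $h$, by moving $\theta_1$ along with $\theta$. Let $\ell$ be the positive multiple of $h$ that maps $\mathbb Z^d$ onto $\mathbb Z$, and call $\ell(y)$ the level of $y$.

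### 5.1 Proof of Theorem 2.2

By Proposition 4.1(b), $\sum_z\bar f_m(0,z)\le Ce^{-cm}$. If $\bar f(0,\cdot)$ had mass less than $1$, then $\mathbb EB_n$ would decay exponentially. By (4.2), so would $\mathbb EZ_n$, which is impossible. Therefore
$$\sum_{m\ge1}\ \sum_{\gamma}P_0(\gamma)\,e^{\langle\theta,\gamma_m\rangle-m\Lambda_a(\theta)}=1,\tag{5.1}$$
where $\gamma$ runs over irreducible bridges of length $m$ from $0$. The same identity holds at nearby tilts. The series converges in a complex neighborhood of $(\theta,\lambda)$, so the implicit function theorem gives analyticity.

Let $(D,T)$ be displacement and length under the probability law (5.1). Differentiation gives
$$x:=\nabla\Lambda_a(\theta)=\frac{ED}{ET},\qquad\nabla^2\Lambda_a(\theta)=\frac{\operatorname{Cov}(D-Tx)}{ET}.$$
In particular $h(x)>0$. If $\langle v,D-Tx\rangle$ vanishes on all irreducible bridges, it vanishes on all bridges. Comparing the bridges with steps $e^*e^*e\,e^*e^*$ and $e^*e^*e^*e^*$ gives $\langle v,e-x\rangle=0$ for all $e\in\mathbb V$. Thus $v=0$, and the Hessian is positive definite. The assertion on $\nabla\Lambda_a(\mathcal U)$ follows by Legendre duality.

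Any other $x'\in\operatorname{int}\mathbb D$ has a subgradient $\theta'\notin\mathcal U$. The affine minorant $\langle\theta',\cdot\rangle-\lambda_0$ of $I_a$ touches it at both $0$ and $x'$, and hence on the whole segment. ∎

### 5.2 A finite-size criterion

Put $\xi_{m,u}(y)=f_m(y,y+u)-\bar f_m(0,u)$. We will use the resolvent identities
$$t-\bar t=t(f-\bar f)\bar t=\bar t(f-\bar f)t.\tag{5.2}$$

**Lemma 5.1.** *Let $1<s\le r\le2$. Suppose that every $F(y)$ depends only on levels below $\ell(y)$, or that every $F(y)$ depends only on levels at least $\ell(y+u)$. Then*
$$\Big\|\sum_yF(y)\xi_{m,u}(y)\Big\|_s\le Cm^d\,\|\xi_{m,u}(0)\|_r\,\Big\|\Big(\sum_y|F(y)|^r\Big)^{1/r}\Big\|_s .$$

*Proof.* It suffices to treat finite sums. Split the sum into residue classes modulo $(2m+1)\mathbb Z^d$. Within a class, the variables $\xi_{m,u}(y)$ depend on disjoint sets of sites, with levels in $[\ell(y),\ell(y+u))$. Order the class by increasing level in the first case and by decreasing level in the second. Then $\xi_{m,u}(y)$ is independent of $F(y)$ and of all earlier variables together, so the terms $d_i$ are martingale differences.

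Burkholder's square function inequality and his inequality for concave functions [B73, Theorems 3.2 and 20.1] give
$$\mathbb E\Big|\sum d_i\Big|^s\le C\,\mathbb E\Big(\sum|d_i|^r\Big)^{s/r}\le C\,\mathbb E\Big(\sum\mathbb E\big[|d_i|^r\,\big|\,\text{past}\big]\Big)^{s/r}.$$
The conditional moments equal $|F(y)|^r\|\xi_{m,u}(0)\|_r^r$. Sum over the classes. ∎

**Lemma 5.2.** *Let $d\ge4$ and $p_d<p^*<\infty$, with $p^*<3$ if $d=4$. There is $s\in(p_d,2\wedge p^*)$ such that $\sum_z\mathbb E\,t(0,z)^s<\infty$ at $\theta$ and at all nearby tilts.*

*Proof.* Put
$$\vartheta=\frac{s-1}{p^*-1},\qquad\beta=\frac{(s-1)(d-1)}2-1.$$
The hypotheses give $\beta>0$ and $\vartheta+\beta>1$ at $s=2\wedge p^*$. Fix a slightly smaller $s$ with the same properties.

We use the following Green function bound [BS02, proof of Theorem 5.1]; see also [BMRS19, Section 5]. If a step law on $\mathbb Z^d$ has an exponential moment, non-zero mean and non-degenerate covariance, its Green function is at most $C(1+|z|)^{-(d-1)/2}$. The constant is uniform under uniform bounds on these three quantities.

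This applies to $\bar f$. Its covariance is non-degenerate because every endpoint of a non-trivial bridge is the endpoint of an irreducible one: run the bridge until just before its last step, retrace it to $0$, and run it again. With (3.1) we obtain
$$\sum_{\ell(z)\ge j}\bar t(0,z)^s\le C(1+j)^{-\beta}.\tag{5.3}$$
Changing the tilt to $\theta'$ changes the weight of a path of length $m$ by a factor at most $e^{C|\theta'-\theta|m}$. So (5.3) and the bound $\sum_z\|f_m(0,z)\|_s\le Ce^{-cm}$ are uniform near $\theta$, as are the constants in Steps 1 and 2.

*Step 1.* Give random functions of $z$ the norm $(\sum_z\mathbb E|\cdot|^s)^{1/s}$. Let $\phi_n$ be the norm of
$$g_n(z)=\sum_{\ell(y)=n}t(0,y)\,\bar t(y,z).$$
Set $K_n(v,z)=\sum_{\ell(y)=n}\bar t(v,y)\bar t(y,z)$, which is at most $\bar t(v,z)\mathbf 1\{\ell(v)\le n\le\ell(z)\}$. By (5.2),
$$g_n(z)=K_n(0,z)+\sum_{m,u}\sum_vt(0,v)\,\xi_{m,u}(v)\,K_n(v+u,z).$$
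Apply the first case of Lemma 5.1 with $r=s$, and then (5.3). The shift by $u$ costs a power of $m$, which the exponential decay absorbs. With $a_k=\sum_{\ell(z)=k}\mathbb E\,t(0,z)^s$, this gives
$$\phi_n^s\le C\Phi_n,\qquad\Phi_n:=\sum_{k\le n}a_k(1+n-k)^{-\beta}.$$

*Step 2.* Let $\Theta_R\ge1$ be the norm of $t(0,z)\mathbf 1\{\ell(z)\le R\}$. It is finite by (4.1). By (5.2), the bridges to $z$ with a cut point at level $n$ have weight
$$g_n(z)+\sum_{m,u}\sum_vg_n(v)\,\xi_{m,u}(v)\,t(v+u,z).$$
Condition on the levels below $n$, which fixes $g_n$, and apply the second case of Lemma 5.1. On $\{\ell\le R\}$ this function has norm at most $C\phi_n\Theta_R$.

A bridge ending above level $N+J$ either has a cut point with level in $[N,N+J]$, or has an irreducible piece jumping over these levels. Minkowski's inequality therefore gives $\Theta_R\le\Theta_{N+J}+\varrho\,\Theta_R$, where
$$\varrho=C\sum_{n=N}^{N+J}\Phi_n^{1/s}+Ce^{-cJ}\sum_{\ell(v)<N}\|t(0,v)\|_s .$$
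By (4.1), $\varrho$ is continuous in the tilt. It suffices to find $N$ and $J$ with $\varrho<1$ at $\theta$.

*Step 3.* Let $s<p<p^*<r$. By (4.1), the sites with $\ell(z)\le n$ and $|z|>Cn$ contribute $O(1)$ to the sums below. Hölder's inequality and Proposition 3.2 give
$$\sum_{\ell(z)\le n}\mathbb E\,t(0,z)^p\le Cn^{d(1-p/r)}.$$
Interpolate with $\sum_{\ell(z)\le n}\bar t(0,z)\le n+1$, and let $p,r\to p^*$. We get $\sum_{k\le n}a_k\le n^{1-\vartheta+o(1)}$, and hence, for large $M$,
$$\sum_{n\le2M}\Phi_n\le M^{1-\vartheta+(1-\beta)^++o(1)}\le M^{1-c}.$$
Take $J=\lceil\log^2M\rceil$. Some window $[N,N+J]\subset[M,2M]$ has $\sum\Phi_n\le CJM^{-c}$. Also $\sum_{\ell(v)<N}\|t(0,v)\|_s\le CM^d$. So $\varrho<1$ for large $M$. ∎

### 5.3 Proof of Theorem 2.3

First, $p^*(\theta)=p^*$. One inequality is (4.3). Conversely, if $p>p^*$, some finite family of bridges with a common endpoint has $L^p$ norm above $1$. Its concatenations make $\|\sum_{j\le n}Z_j\|_p$ grow exponentially.

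If $\Lambda_q(\theta)<\Lambda_a(\theta)$, Lemma 4.3 gives $\mathbb EZ_n\le e^{-cn}+\|Z_n\|_pe^{-cn(1-1/p)}$, so $p^*=1$. If $\Lambda_q(\theta)=\Lambda_a(\theta)$, every subgradient of $\Lambda_q$ at $\theta$ is one of $\Lambda_a$, and thus equals $x=\nabla\Lambda_a(\theta)$. So Lemma 4.2 applies, and $p^*\ge p_d$ as in Section 4.2.

*Proof of (a) and (b) when $p^*<\infty$.* Under the hypothesis of (b), Lemma 5.2 and supermultiplicativity give $p^*\ge s>1$ at all nearby tilts. This proves (b).

For (a), fix $s\in(1,p_d)$. There is $r\in(p_d,2)$ such that
$$V_r\in L^s\qquad\text{and}\qquad\sum_u\|\xi_{m,u}(0)\|_r\le Ce^{-cm}.$$
If $p^*=p_d$, this follows from Propositions 3.2 and 4.1(b). If $p^*>p_d$, take for $r$ the exponent of Lemma 5.2.

By (5.1) and the renewal theorem, $b_n=\mathbb EB_n\le1$ converges to some $b>0$. Set $b_n=0$ for $n<0$. Keeping track of lengths in (5.2) gives
$$B_n(0)-b_n=\sum_{m,u}\sum_y\Big(\sum_jt_j(0,y)\,b_{n-j-m}\Big)\xi_{m,u}(y).$$
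The bracket lies in $[0,t(0,y)]$ and converges to $b\,t(0,y)$. By Lemma 5.1 and dominated convergence, $B_n(0)$ is Cauchy in $L^s$. Its limit $B_\infty(0)$ has mean $b$.

By (4.2), $Z_n$ is bounded in $L^s$, and $\mathbb EZ_n$ is bounded away from $0$. By ergodicity, almost surely $B_\infty(y)>0$ for some $y$. Since $Z_n\ge c^{|y|}B_{n-|y|}(y)$, the sequence $(1/Z_n)$ is tight. This proves (a).

*Proof of (a) and (b) when $p^*=\infty$.* By continuity, (4.3) bounds $Z_n$ in every constant environment with value in $\Sigma$. So the rows of $w$ sum to at most $1$. Suppose they summed to less with positive probability. Then the averaged $w$-walk would be killed with a fixed probability at each new site, and $\sum_z\bar t(0,z)$ would be finite. This contradicts (5.1).

So $w$ is itself an environment satisfying Assumption A, and $W_n\equiv1$. It is non-nestling, since Jensen's inequality gives $\sum_ew(0,e)h(e)\ge\log(1/\rho)$. Its log-moment generating functions are $\Lambda_q(\theta+\cdot)-\lambda$ and $\Lambda_a(\theta+\cdot)-\lambda$, so its velocity is $x$. By [Y11], the rate functions of a non-nestling walk in $d\ge4$ agree near its velocity. Hence $I_q=I_a$ near $x$, and $\Lambda_q=\Lambda_a$ near $\theta$.

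*Proof of (c).* The set $\mathcal U$ is connected and contains $0$, where equality holds. At some $e\in\mathbb V$ we have $I_a(e)<I_q(e)$ [Y11, Proposition 4]. For both pairs $(\Lambda,I)$ we have $\Lambda(\tau e)-\tau\to-I(e)$ as $\tau\to\infty$, so equality fails at $\tau e$ for large $\tau$. By (b), there is $\theta\in\mathcal U$ with $p^*(\theta)=p_d$. At $x=\nabla\Lambda_a(\theta)$ we have $I_q(x)=I_a(x)$.

Let $p>p_d$. By (4.2), there are $m,z$ with $\|t_m(0,z)\|_p=e^{gm}>1$. Concatenate $\lfloor\epsilon n/m\rfloor$ such bridges. Complete them to length $n$ by a bridge with velocity within $\delta/2$ of $x'=(x-\epsilon z/m)/(1-\epsilon)$.

The tilt $\nabla I_a(x')$ is within $C\epsilon$ of $\theta$. The renewal theorem and the law of large numbers at that tilt show that the completing bridges have mean $w$-weight at least $ce^{-C(\epsilon^2+\delta)n}$. By independence,
$$I^{(p)}(x)\le I_a(x)-g\epsilon+C\epsilon^2.$$
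Take $\epsilon$ small. ∎

### 5.4 Proof of Theorem 2.4

Let $\sigma_y=\pm1$ be independent fair signs. For a small $\nu\geq0$ put
$$\omega(y,e_1)=(1-\nu)\frac{3+\varepsilon\sigma_y}4,\qquad\omega(y,-e_1)=(1-\nu)\frac{1-\varepsilon\sigma_y}4,$$
and give each other step probability $\nu/(2d-2)$. A superscript will indicate the value of $\nu$.

At $\nu=0$ this is a one-dimensional non-nestling walk. By Solomon's formula [So75], its speed $v(\varepsilon)\in(0,1)$ is strictly decreasing in $\varepsilon$. By [CGZ00], $I_a^0$ vanishes only at $v(\varepsilon)$. For $\varepsilon>0$, the two rate functions agree in $[-1,1]$ only at $0$ and $v(\varepsilon)$; see [CGZ00, Proposition 5] and [YZ10, Section 1.4].

We claim that, for each $\varepsilon$ and $\tau\in\mathbb R$,
$$\limsup_{\nu\downarrow0}\Lambda_a^\nu(\tau e_1)\le\Lambda_a^0(\tau).\tag{5.4}$$
Take $\theta=\tau e_1$ and $\lambda>\Lambda_a^0(\tau)$. By (2.1) in dimension one, there is a multiple $\theta_1\ne\theta$ of $e_1$ for which $\rho$ is bounded away from $1$ for small $\nu$. Here $\ell(y)=\pm y_1$.

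Let $u_L(\nu)=\sum_{\ell(z)=L}\bar t(0,z)$. It is continuous in $\nu$ by (4.1). Moreover $u_L(0)\to0$ as $L\to\infty$, because $\sum_n\mathbb EZ_n<\infty$ at $\nu=0$.

Between the hitting times of levels $jL$ and $(j+1)L$, cut a path at its last visit to level $jL$. The first parts from $y$ to $y'$ have total weight at most $\rho^{|y-y'|}/(1-\rho)$. The second parts are bridges in disjoint slabs. So $u_{kL}\le(Cu_L)^k$, with $C$ independent of $L$ and of small $\nu$. Choose $L$ large and then $\nu$ small. Since $u_{n+1}\ge cu_n$, we get $\sum_nu_n<\infty$. By (4.2), $\mathbb EZ_n$ is bounded, which proves (5.4).

By duality, (5.4) implies
$$\liminf_{\nu\downarrow0}I_a^\nu(v_\nu e_1)\ge I_a^0(v)\qquad\text{whenever }v_\nu\to v.\tag{5.5}$$

For $\varepsilon=1/2$, let $x_\nu=v_\nu e_1$ be a zero of $I_q^\nu$. It can be taken on the axis by convexity and symmetry. Both rate functions vanish there, and (5.5) forces $v_\nu\to v(1/2)$.

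For $\varepsilon=1/4$, we have $I_a^0(v(1/2))<I_q^0(v(1/2))$. Forbid transverse steps, and apply (4.5) in dimension one with $p=p_d$. Together with (5.5), this gives, for small $\nu$,
$$I^{(p_d),\nu}(x_\nu)\le I_a^0(v_\nu)-c-\log(1-\nu)<I_a^\nu(x_\nu).$$
By Theorem 2.1, the rate functions differ at $x_\nu$.

Fix such a $\nu>0$ and take $x=x_\nu$. By the main theorem of [BMRS19], for $d\geq4$ equality holds at any fixed non-zero interior point once $\varepsilon$ is small. ∎

## 6. Decay of irreducible bridges: proof of Proposition 4.1

We return to the setting of Section 4.1, where $\rho=1$ is allowed.

### 6.1 Leaving a slab

**Lemma 6.1.** *Assume* (E), *and fix $A>0$. For large $R$,*
$$\mathbb E\,\Pi_0\big(\text{the walk reaches distance }R\text{ without leaving }\{|h|\le A\log R\}\big)\le e^{-\sqrt R}.$$

*Proof.* If $\mathbb E\sum_e\pi(0,e)<1$, the averaged walk is killed with a fixed probability at each new site, and the bound is immediate. So assume that $\pi$ is stochastic. Fix a small $\eta>0$.

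*Step 1: going down is cheap.* Take $z=z_k$ from (E) with $\epsilon=\eta$, and put $K=h(z)$. Let $U$ be the $\Pi_0$-probability of reaching $\{h\ge2\eta K\}$ before $\{h<-K\}$. A bridge from $-z$ to $0$ followed by such a path is again a bridge. Hence
$$t(-z,0)\,e^{2\eta K}\,U\le\sum_{2\eta K\le h(z')<2\eta K+h_1}t(-z,z').$$
The right side has bounded mean by (3.1). So (E) implies that $U\to0$ in probability as $k\to\infty$.

Let $Q(y)$ be the $\Pi_y$-probability of descending by at least $K$ within $M$ steps, without rising above $h(y)$. By ellipticity, the walk leaves every slab almost surely. Begin with $\lceil2\eta K/h_1\rceil$ forced steps $-e^*$, and take $k$ and then $M$ large. We find that $Q(y)\ge e^{-C\eta K}$ with probability at least $1-\eta$, while always $Q(y)\ge e^{-CK}$.

Thus $\mathbb E\log Q(y)\ge-C_1\eta K$, with $C_1$ independent of $\eta$. Fix $s>0$ so small that $\mathbb EQ(y)^{-s}\le e^{2sC_1\eta K}$.

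*Step 2: iteration.* Let $Q_j$ be the $\Pi_0$-probability of entering the half-spaces $\{h\le-iK\}$, $i=1,\dots,j$, each within $M$ steps of entering the previous one. Let $\chi$ be the conditional law of the last entrance point. Then
$$Q_{j+1}\ge Q_j\sum_y\chi(y)Q(y).$$
The pair $(Q_j,\chi)$ depends only on $\{h>-jK\}$, so it is independent of these $Q(y)$. Jensen's inequality gives $\mathbb EQ_j^{-s}\le e^{2sC_1\eta Kj}$. Therefore
$$\mathbb P\big(Q_j<e^{-3C_1\eta Kj}\big)\le e^{-cj}.$$

*Step 3: many chances to leave.* Take $j=\lceil3A\log R/K\rceil$ and $b=jM$. Call $y$ good if $Q_j\circ T_y\ge e^{-3C_1\eta Kj}$. If $\eta$ was chosen small in terms of $A$, then from a good site in the slab the walk leaves it within $b$ steps with probability at least $R^{-1/4}$.

Tile $\mathbb Z^d$ by cubes of side $b$, and call a cube good if all its sites are good. These events have a bounded range of dependence, measured in cubes. Each fails with probability at most $b^de^{-cj}$, which tends to $0$. Let $m=\lfloor R/(db)\rfloor$. By the Peierls bound, outside an event of probability $e^{-m}$, every connected set of $m$ cubes containing the cube of $0$ has at least $m/2$ good cubes.

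In that case, a path to distance $R$ visits good sites at $cm$ successive stopping times more than $b$ steps apart. By the strong Markov property, the expectation in the lemma is at most $e^{-m}+(1-R^{-1/4})^{cm-1}$. Since $m\ge cR/\log R$, the lemma follows. ∎

For $a>0$, let $U_a$ be the $\Pi_0$-probability of reaching $\{h\ge a\}$. Let $U_a(R)$ be the probability of doing so and of having reached distance $R$ by the first such time.

**Corollary 6.2.** *Assume* (E). *For all $\epsilon,A>0$ there is $C$ such that, for all $a>0$,*
$$\mathbb EU_a(R)\le CR^{-A}\quad\text{if }R\ge e^{\epsilon a},\qquad\qquad\mathbb EU_a\le Ce^{-(1-\epsilon)a}.$$

*Proof.* Suppose that $v$ is a lowest point of the walk before it reaches $\{h\ge a\}$. From its first visit to $v$ onwards, the path is a bridge. By the Markov property and (3.1), this event has mean probability at most $Ce^{h(v)-a}$.

Take $A'>\max(1/\epsilon,A+d)$ and $R\geq e^{\epsilon a}$ large. Consider paths whose maximal distance lies in $[R,2R)$. Either they stay in $\{|h|\le A'\log R\}$, or they have a lowest point with $h(v)<-A'\log R$. So they contribute at most $e^{-\sqrt R}+CR^{d-A'}$. Summing over dyadic scales gives the first bound.

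For the second, use $\mathbb EU_a\le CR^de^{-a}+\mathbb EU_a(R)$ with $R=e^{\epsilon a/d}$. ∎

### 6.2 Skeletons

Fix $L\ge3h_1$, so that the slab $\{0\le h<L\}$ is connected. We cut a bridge $\gamma$ of length $n$ from $0$ to $z$ into blocks.

Start with $y_0=0$. Given $y_{i-1}\ne z$, let $\sigma_k$ be the first time at which $h(\gamma)\ge h(y_{i-1})+kL$, or $n$ if there is none. Let $k_i$ be the least $k\ge1$ such that $h(\gamma)\ge h(y_{i-1})$ throughout $[\sigma_k,n]$, and put $y_i=\gamma_{\sigma_{k_i}}$. Stop when $y_m=z$. The *skeleton* is $(k_i,y_i)_{i\le m}$. It satisfies
$$0<h(y_i-y_{i-1})<(k_i+1)L.$$

The bridges with a given skeleton form a product set $\Gamma_1\times\dots\times\Gamma_m$. With $y_{-1}=0$, the set $\Gamma_i$ consists of the paths from $y_{i-1}$ to $y_i$ which

- stay at heights at least $h(y_{i-2})$;
- stay below $h(y_i)\wedge(h(y_{i-1})+k_iL)$ before their last step;
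- if $k_i\ge2$, go below $h(y_{i-1})$ after reaching height $h(y_{i-1})+(k_i-1)L$.

Let $\mathcal N(X)=\mathbb EX^{1/4}$ in case (a) of Proposition 4.1, and $\mathcal N(X)=\|X\|_p$ in case (b). In both cases $\mathcal N$ is monotone and subadditive, and $\mathcal N(t(0,z))\le1$.

**Lemma 6.3.** *For large $L$ there are numbers $b(k,\Delta)\ge0$ such that, for every skeleton,*
$$\mathcal N\Big(\prod_iw(\Gamma_i)\Big)\le\prod_ib(k_i,y_i-y_{i-1}),$$
*and such that $\sum_\Delta b(1,\Delta)<\infty$ and $\sum_{k\ge2}\sum_\Delta e^kb(k,\Delta)\le1/4$.*

**Proof of Proposition 4.1 (assuming Lemma 6.3).** Choose $R_0$ and $\varsigma\in(0,1)$ with
$$e\sum_{|\Delta|>R_0}b(1,\Delta)\le\tfrac14,\qquad\varsigma e\sum_\Delta b(1,\Delta)\le\tfrac14.$$
Call block $i$ *short* if $k_i=1$ and $|y_i-y_{i-1}|\le R_0$.

If block $i$ is short and $1<i<m$, then $\Gamma_i$ contains a path of bounded length which never goes below $h(y_{i-1})$, because the slab is connected. This path has $\pi$-probability at least a constant $\delta>0$, while all of $\Gamma_i$ has $\pi$-probability at most $1$. So it carries at least a fraction $\delta$ of $w(\Gamma_i)$. Using it makes $y_{i-1}$ a cut point. Hence, if the skeleton has $N$ short blocks, irreducible bridges carry at most a fraction $(1-\delta)^{N-2}$ of its weight. For any $\eta>0$,
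$$f(0,z)\le(1-\delta)^{\eta h(z)-2}\,t(0,z)+\sum_{\text{skeletons with }N\le\eta h(z)}\ \prod_iw(\Gamma_i).$$

By our choices, the sum of $\varsigma^N\prod_ie^{k_i}b(k_i,y_i-y_{i-1})$ over all skeletons is at most $\sum_{m\ge1}(3/4)^m=3$. Also $\sum_ik_i\ge h(z)/(2L)$. So $\mathcal N$ of the last sum is at most $3\varsigma^{-\eta h(z)}e^{-h(z)/(2L)}$. For small $\eta$ we obtain
$$\mathcal N(f(0,z))\le Ce^{-ch(z)}.\tag{6.1}$$

In case (a), given $A$, use (6.1) when $|z|<e^{ch(z)/(2A)}$. Otherwise use $f(0,z)\le e^{h(z)}U_{h(z)}(|z|)$ and Corollary 6.2. This gives (H1).

In case (b), (6.1) and (4.1) give
$$\|f_m(0,z)\|_p\le\min\big(Ce^{-ch(z)},\rho^me^{h(z)}\big)\le Ce^{-c'm}.$$
Since $f_m(0,z)\le e^{h_1m}$, interpolation preserves exponential decay for some $r>p$. Only sites with $|z|\le m$ contribute to the sum. ∎

### 6.3 Proof of Lemma 6.3

Consider a block set $\Gamma$ with index $k$, translated to run from $0$ to $\Delta$. Write $a=h(\Delta)<(k+1)L$.

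*Case (a).* The weight $w(\Gamma_i)$ depends only on heights in $[h(y_{i-2}),h(y_i))$. So the even blocks are independent, and so are the odd ones. By the Cauchy–Schwarz inequality,
$$\mathbb E\prod_iw(\Gamma_i)^{1/4}\le\prod_i\big(\mathbb E\,w(\Gamma_i)^{1/2}\big)^{1/2}.$$
Take $\epsilon=1/(40d)$ and $R=e^{\epsilon(k+1)L}$. If $|\Delta|\ge R$, then $w(\Gamma)\le e^aU_a(|\Delta|)$, and Corollary 6.2 gives $\mathbb E\,w(\Gamma)^{1/2}\le C|\Delta|^{-4d}$. Since always $w(\Gamma)\le e^a$, this settles $k=1$.

If $k\ge2$, the path rises by $(k-1)L$, returns to a site $v$ of negative height, and then rises by at least $a$. Hence
$$w(\Gamma)\le e^aU_a(R)+U_{(k-1)L}\sum_{|v|<R}e^a\,U_a\circ T_v .$$
By the Cauchy–Schwarz inequality, Corollary 6.2 and $k+1\le3(k-1)$,
$$\mathbb E\,w(\Gamma)^{1/2}\le CR^{-4d}+C\big(e^{-(1-\epsilon)(k-1)L}R^{d+1}\big)^{1/2}\le CR^{-4d}.$$
So for $k\ge2$ we may take $b(k,\Delta)=C(|\Delta|\vee R)^{-2d}$, with $C$ independent of $k$ and $L$. Its sum over $\Delta$ is at most $Ce^{-(k+1)L/40}$. Take $L$ large.

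*Case (b).* Consider the part of the path after its last visit to $\{h<0\}$, or the whole path if there is no such visit. Let $v$ be a lowest point of this part. Then $0\le h(v)<h_1$, and the path from $v$ onwards is a bridge. The part before $v$ has length at least $|v|\vee((k-1)L/h_1)$. Therefore
$$w(\Gamma)\le C\sum_{0\le h(v)<h_1}\rho^{\,|v|\vee((k-1)L/h_1)}\;t(v,\Delta).$$
The right side depends only on heights in $[0,h(\Delta))$, so these upper bounds are independent for different blocks. Let $b(k,\Delta)$ be its $L^p$ norm when $0<h(\Delta)<(k+1)L$, and zero otherwise.

Since $p\le p^*$, (4.1) gives $\|t(v,\Delta)\|_p\le1\wedge\big(\rho^{|\Delta-v|}e^{(k+1)L}\big)$. Thus
$$\sum_\Delta b(k,\Delta)\le C(kL)^{2d}\rho^{(k-1)L/h_1},$$
with $C$ independent of $k$ and $L$. Again take $L$ large. ∎
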